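\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3.2cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{section}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lettertheorem}{Theorem}
\renewcommand{\thelettertheorem}{\Alph{lettertheorem}}
\newtheorem{lettercorollary}[lettertheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\DD}{\mathcal{D}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Per}{Per}
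\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ric}{Ric}

\title[Soap bubbles in products of hyperbolic spaces]{The embedded soap bubbles and isoperimetric regions of a product of two hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the uniqueness problems of Hsiang and Hsiang in $\HH^m\times\HH^k$ and $\HH^m\times\R^k$, for all $m,k\ge2$ and all curvatures of the hyperbolic factors. For each $H$ above the volume entropy there is, up to isometry, exactly one closed connected embedded hypersurface of constant mean curvature $H$. These hypersurfaces are strictly convex spheres, those with a common center foliate the complement of that center, and the regions they bound are precisely the isoperimetric regions. The proof rests on monotone and piecewise monotone quantities along the profile curve, as in Silva Neto's study of bi-rotational self-shrinkers. A new pair of such quantities controls the Jacobi operator. Among hypersurfaces invariant under the isotropy group, the classification holds in every product of two rank one symmetric spaces of noncompact type. Combined with Kalaj's recent proof of the Gromov--Ros conjecture, it solves the isoperimetric problem in those products as well.
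\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

Let $M^{n+1}$ be a simply connected symmetric space of nonpositive curvature, and let $\Sigma=\partial\Omega$ be a closed connected embedded hypersurface, with outer unit normal $\nu$ and mean curvature $H=\dive_\Sigma\nu$. Under a variation with normal speed $u$,
\begin{equation}\label{eq:first}
\frac{d}{dt}|\Sigma|=\int_\Sigma Hu,\qquad \frac{d}{dt}|\Omega|=\int_\Sigma u .
\end{equation}
Thus $\Sigma$ is critical for area at fixed volume exactly when $H$ is constant, and we then call it a \emph{bubble}. In this paper bubbles are always embedded. An \emph{isoperimetric region} is a set of least perimeter among all sets with the same finite positive volume. Sets that differ by a null set are identified.

In Euclidean and real hyperbolic space, the bubbles are the geodesic spheres \cite{Alexandrov} and the isoperimetric regions are the geodesic balls (see \cite{Ritore}). In a nonflat space of higher rank, geodesic spheres do not have constant mean curvature, and in general no explicit candidate takes their place. W.-T.~Hsiang and W.-Y.~Hsiang \cite{HH} initiated in 1989 the study of the two resulting questions:
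\begin{itemize}
\item[(Q1)] Are two bubbles with the same mean curvature congruent?
\item[(Q2)] Are two isoperimetric regions with the same volume congruent?
\end{itemize}

We consider products $M=M_1\times M_2$ in which each factor is a Euclidean space or a rank one symmetric space of noncompact type, with any scaling of its metric, and
\[
\dim M_1=p+1,\qquad \dim M_2=q+1,\qquad p,q\ge1,\qquad n=p+q+1.
\]
Fix $o=(o_1,o_2)\in M$, and let $x$ and $y$ be the distances to $o_1$ and $o_2$ in the two factors. The product $\GG$ of the two isotropy groups has the level sets of $(x,y)$ as its orbits, so its orbit space is the closure of the quadrant $\QQ:=\{x>0,\ y>0\}$. We call $\GG$-invariant sets and functions \emph{bi-radial}. When both factors have constant curvature, $\GG=O(p+1)\times O(q+1)$.

A bi-radial hypersurface is described by its profile curve $\gamma(s)=(x(s),y(s))$. If $s$ is the arclength and $\nu=(\sin\theta,\cos\theta)$, the mean curvature equals $H$ if and only if
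\begin{equation}\label{eq:flow}
\left\{\begin{aligned}
x'&=\cos\theta;\\
y'&=-\sin\theta;\\
\theta'&=H-A(x)\sin\theta-B(y)\cos\theta,
\end{aligned}\right.
\end{equation}
where $A(x)$ and $B(y)$ are the mean curvatures of the geodesic spheres of $M_1$ and $M_2$. They decrease to limits $h_1$ and $h_2$ at infinity, and
\[
h:=\sqrt{h_1^2+h_2^2}
\]
is the volume entropy of $M$. For example, in $\HH^{p+1}\times\HH^{q+1}$ with both curvatures $-1$ we have $A=p\coth x$, $B=q\coth y$ and $h=\sqrt{p^2+q^2}$.

For products of Euclidean and real hyperbolic spaces, Hsiang and Hsiang \cite{HH} proved that bubbles and isoperimetric regions are rotationally symmetric in each factor. With two factors, this reduces (Q1) and (Q2) to the system \eqref{eq:flow}. In $\HH^m\times\R$ the system has a first integral, and they found the bubbles by quadrature. Hsiang \cite{Hsiang92} continued the study of invariant bubbles, and of the lower bound for their mean curvature, in other symmetric spaces. The stability of the bubbles of $\HH^2\times\R$ was studied by Souam \cite{Souam}. De~Lima, Elbert and Nelli \cite{dLEN} proved stability in $\HH^m\times\R$ and completed the answer to (Q2) there, filling a gap in the original argument. First integrals also underlie the work of Pedrosa \cite{Pedrosa} and Pedrosa and Ritor\'e \cite{PedrosaRitore} on other products with a one-dimensional factor. Petean and Ruiz \cite{PeteanRuiz} studied the analogue of \eqref{eq:flow} in $\R^k\times\s^m$. When both factors have dimension at least two, no first integral is available. To our knowledge, (Q1) and (Q2) have remained open in every such nonflat product, including $\HH^2\times\HH^2$ and $\HH^2\times\R^2$.

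\subsection{The results}

Both questions have an affirmative answer when the two factors have constant curvature. We begin with (Q1).

\begin{lettertheorem}[Alexandrov's theorem in a product]\label{thmA}
Suppose that each of $M_1$ and $M_2$ is a Euclidean or a real hyperbolic space. Then $M$ contains a bubble of mean curvature $H$ if and only if $H>h$, and this bubble is unique up to isometries of $M$.
\end{lettertheorem}

Constant curvature is needed only to show that every bubble is bi-radial about some point. The classification of the bi-radial ones also allows complex, quaternionic and octonionic hyperbolic factors.

\begin{lettertheorem}[The family of bi-radial bubbles]\label{thmB}
A bi-radial bubble $\Sigma_H=\partial\Omega_H$ of mean curvature $H$ exists in $M$ if and only if $H>h$, and it is unique. Moreover,
\begin{enumerate}
\item[(i)] $\Sigma_H$ is diffeomorphic to $\s^n$ and has positive definite second fundamental form;
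\item[(ii)] the hypersurfaces $\Sigma_H$, $H>h$, form a smooth foliation of $M\setminus\{o\}$;
\item[(iii)] the volume $V(H):=|\Omega_H|$ satisfies $V'<0$ and maps $(h,\infty)$ onto $(0,\infty)$.
\end{enumerate}
\end{lettertheorem}

We say that a factor has the \emph{ball property} if its isoperimetric regions are exactly its geodesic balls. This is classical in constant curvature. For the other rank one spaces it is the Gromov--Ros conjecture, proved in a recent preprint of Kalaj \cite[Theorem~1.1]{Kalaj}. We state it as a hypothesis to keep that dependence visible.

\begin{lettertheorem}[The isoperimetric problem]\label{thmC}
Suppose that both factors have the ball property, as is the case in $\HH^m\times\HH^k$ and $\HH^m\times\R^k$. Then the isoperimetric regions of $M$ are exactly the regions $\Omega_H$, $H>h$, and their images under isometries. In particular, there is exactly one isoperimetric region of each volume, up to isometry.
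\end{lettertheorem}

\begin{lettercorollary}[The isoperimetric profile]\label{thmD}
Under the same hypothesis, the least perimeter $\mathcal I_M(v)$ of a set of volume $v$ is a smooth function of $v\in(0,\infty)$, with $\mathcal I_M'(V(H))=H$ and $\mathcal I_M''<0$.
\end{lettercorollary}

\begin{remark}[Scope]
We claim no novelty for the reduction to \eqref{eq:flow}, for the threshold $h$, or for existence alone, for which see \cite{HH,Hsiang92}. We prove them to keep the paper self-contained. Our contribution is the uniqueness, the foliation, and the resulting solution of the isoperimetric problem. Products of three or more factors lead to a partial differential equation and are not treated here. Nor do we decide (Q1), without the symmetry assumption, when a factor has nonconstant curvature.
\end{remark}

\subsection{The method}

One of our tools is adapted from the work of Silva Neto \cite{SN} on self-shrinkers invariant under $O(p+1)\times O(q+1)$. There, first integrals of simpler subsystems become piecewise monotone quantities for the full system. Their derivatives change sign only on explicit separatrices, and their values at the endpoints of a trajectory then dictate their signs. We apply this scheme to \eqref{eq:flow} in the first of the three steps below, and the second resembles it.

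Write $A=f'/f$ and $B=g'/g$, let $F$ and $G$ be the primitives of $f$ and $g$ that vanish at $0$, and put $a:=-A'$ and $b:=-B'$. The first pair,
\begin{equation}\label{eq:IJ}
I:=f(x)\sin\theta-HF(x),\qquad J:=g(y)\cos\theta-HG(y),
\end{equation}
is the counterpart of the pair in \cite{SN}. In Euclidean space it goes back to Hsiang, Teng and Yu \cite{HTY} and Hsiang \cite{Hsiang82}. It shows that the profile curve is a graph over both axes, and it bounds its length.

Next, with $\kappa:=\theta'$, the function $K:=fg\kappa$ would be conserved if $a$ and $b$ were equal constants. For the Gaussian weight this is the integral of Abresch and Langer \cite{AL}. Here $K$ is piecewise monotone, with separatrix $\{a(x)=b(y)\}$. It vanishes at both endpoints, and this forces convexity.

The new ingredient is a second pair. If $L$ is the Jacobi operator, then
\[
P:=L(x\sin\theta)\qquad\text{and}\qquad Q:=L(y\cos\theta)
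\]
are explicit functions of $(x,y,\theta)$, which measure the effect on the mean curvature of dilating one factor. We find that $P$ decreases and $Q$ increases along the profile curve of every bi-radial bubble. It follows that $L$ has no bi-radial kernel and that the bi-radial solution of $L\phi=1$ is positive. The first fact gives uniqueness, by deforming $M$ to Euclidean space. The second gives the foliation.

Testing a linearized equation against dilations is familiar from the uniqueness theory of ground states \cite{Kwong}. The passage from nondegeneracy to uniqueness by continuation is used, for instance, in \cite{FL}, and deformation arguments for constant mean curvature spheres in dimension three appear in \cite{DM,MMPR}.

\subsection{Organization}

Section~\ref{sec:profile} studies a single profile curve by means of $I$, $J$ and $K$. Section~\ref{sec:jacobi} introduces $P$ and $Q$ and applies them to the Jacobi operator. Section~\ref{sec:bubbles} classifies the bubbles, and Section~\ref{sec:iso} the isoperimetric regions. The lettered statements are assembled from the following ones.

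\begin{itemize}\setlength{\itemsep}{1pt}
\item[]\textbf{Theorem~\ref{thmA}} follows from Theorem~\ref{thm:unique} and Proposition~\ref{prop:reflection}.
\item[]\textbf{Theorem~\ref{thmB}.} Existence and uniqueness are Theorem~\ref{thm:unique}, item (i) is contained in Proposition~\ref{prop:convex} and Corollary~\ref{cor:elementary}, and items (ii) and (iii) are Theorem~\ref{thm:foliation}.
\item[]\textbf{Theorem~\ref{thmC}} and \textbf{Corollary~\ref{thmD}} are deduced from Propositions~\ref{prop:symm} and~\ref{prop:rigid} at the end of Section~\ref{sec:iso}.
\end{itemize}

\section{The profile system}\label{sec:profile}

In this section $\Sigma=\partial\Omega$ is an arbitrary bi-radial bubble, of mean curvature $H\in\R$. We determine the shape of its profile curve and bound its size. A prime on $f$, $g$, $A$, $B$ or $\alpha$ denotes the derivative in the variable of that function. Along the profile curve, all other primes denote $d/ds$.

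\subsection{The system and its symmetries}

The geodesic sphere of radius $x$ in $M_1$ has principal curvatures $c\coth(cx)$ and $2c\coth(2cx)$, with multiplicities $p-d$ and $d$. Here $c>0$ fixes the scale, and $d=0,1,3,7$ in the real, complex, quaternionic and octonionic cases. Euclidean space is the limit $c=0$. Thus
\begin{equation}\label{eq:A}
A(x)=(p-d)\,c\coth(cx)+2dc\coth(2cx)=\frac{f'(x)}{f(x)},
\end{equation}
where $f(x):=(c^{-1}\sinh(cx))^p\cosh^d(cx)$. The functions $B$ and $g$ are defined in the same way from $M_2$. We need only the following properties.

\begin{lemma}[The coefficients]\label{lem:coef}
On $(0,\infty)$:
\begin{enumerate}
\item[(i)] $A$ decreases strictly from $\infty$ to $h_1=(p+d)c$, and $a=-A'$ decreases strictly from $\infty$ to $0$;
\item[(ii)] $\alpha(x):=xA(x)$ satisfies $\alpha'\ge0$ and $\alpha''\ge0$, and it extends to an even analytic function with $\alpha(0)=p$;
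\item[(iii)] $AF/f<1$, and $AF/f\to p/(p+1)$ as $x\to0$.
\end{enumerate}
The same holds for $B$, $b$, $g$ and $G$, with $q$ in place of $p$.
\end{lemma}

\begin{proof}
Item (i) is read from \eqref{eq:A}, since $(\coth t)'=-1/\sinh^2t$. For (ii), write $\alpha(x)=(p-d)\chi(cx)+d\chi(2cx)$ with $\chi(t):=t\coth t$. The function $\chi$ is even and analytic, $\chi(0)=1$, and $\chi''=2(\chi-1)/\sinh^2t>0$. For (iii), $F(x)=\int_0^xf'/A<f(x)/A(x)$ because $A$ decreases, and the limit follows from $f\sim x^p$ and $A\sim p/x$.
\end{proof}

We now describe the profile curve. Choose a geodesic line through $o_i$ in each factor, and let $\Pi\cong\R^2$ be their product. The normal $\nu$ at a point of $\Sigma$ is orthogonal to the orbit of that point and is fixed by its stabilizer. Hence $o\notin\Sigma$, and $\nu$ is tangent to $\Pi$ along $\Sigma\cap\Pi$. Since $\Sigma$ is analytic by elliptic regularity, $\Sigma\cap\Pi$ is a compact embedded analytic curve. It is symmetric in both axes and meets them orthogonally. Its part $\gamma$ in $\overline\QQ$ is the image of $\Sigma$ in the orbit space, and so it is connected. Therefore $\gamma$ is either a simple closed curve in $\QQ$, or a simple arc in $\QQ$ with both endpoints on the axes.

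We parametrize $\gamma$ by arclength on $[0,\ell]$, with $\nu=\sin\theta\,\nabla x+\cos\theta\,\nabla y$ and $\gamma'=(\cos\theta,-\sin\theta)$. The principal curvatures of $\Sigma$ are $\kappa=\theta'$, those of the sphere of radius $x$ in $M_1$ multiplied by $\sin\theta$, and those of the sphere of radius $y$ in $M_2$ multiplied by $\cos\theta$. Their sum is
\begin{equation}\label{eq:H}
H=\kappa+A\sin\theta+B\cos\theta,
\end{equation}
which gives \eqref{eq:flow}. The area element is a constant multiple of $\Phi\,ds$, where
\begin{equation}\label{eq:Phi}
\Phi:=f(x)g(y),\qquad \Phi'=(A\cos\theta-B\sin\theta)\Phi .
\end{equation}
Exchanging the factors and replacing $(x,y,\theta,s)$ by $(y,x,\frac\pi2-\theta,\ell-s)$ preserves \eqref{eq:flow}. We call this the \emph{mirror symmetry}.

\begin{lemma}[Simple zeros]\label{lem:simple}
At points of $\gamma$ in $\QQ$, all zeros of $\sin\theta$ and of $\cos\theta$ are simple.
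\end{lemma}

\begin{proof}
If $\sin\theta=\theta'=0$ at such a point, then the horizontal line through it solves \eqref{eq:flow} with the same initial data, and so it contains $\gamma$. This is impossible for a closed curve and for an arc with two endpoints on the axes. For $\cos\theta$, use the vertical line.
\end{proof}

\subsection{The functions \texorpdfstring{$I$}{I} and \texorpdfstring{$J$}{J}}

The function $I$ in \eqref{eq:IJ} is a first integral of \eqref{eq:flow} when $B=0$, and $J$ is one when $A=0$. In general, \eqref{eq:H} gives
\begin{equation}\label{eq:dIJ}
\left\{\begin{aligned}
I'&=f\cos\theta\,(A\sin\theta+\kappa-H)=-Bf\cos^2\theta,\\
J'&=g\sin\theta\,(H-\kappa-B\cos\theta)=Ag\sin^2\theta .
\end{aligned}\right.
\end{equation}
By Lemma~\ref{lem:simple}, $I$ is strictly decreasing and $J$ is strictly increasing.

\begin{proposition}[The profile curve is a bigraph]\label{prop:graph}
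The curve $\gamma$ runs from a point $(0,y_0)$ to a point $(x_0,0)$. With the normalization $\theta(0)=0$, we have $\theta(\ell)=\frac\pi2$ and
\[
0<\theta<\tfrac\pi2,\qquad I<0,\qquad J<0\qquad\text{on }(0,\ell).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the endpoints.} The strict monotonicity of $I$ excludes a closed curve. Since $I=0$ on the $y$-axis and $J=0$ on the $x$-axis, the two endpoints lie on different axes. The image of $\Omega$ is the bounded component of $\overline\QQ\setminus\gamma$, which contains the origin. Hence $\nu=(0,1)$ at the endpoint on the $y$-axis. This endpoint is therefore $\gamma(0)$, and we may take $\theta(0)=0$. The four reflected copies of $\gamma$ form a smooth simple closed curve, traversed clockwise, with tangent angle $-\theta$. The theorem of turning tangents gives $4\theta(\ell)=2\pi$. The signs of $I$ and $J$ follow from $I(0)=0=J(\ell)$.

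\emph{Step 2: $\theta\ge0$.} Suppose that $\theta$ is negative at some instant, and let $s_1\ge0$ be the last earlier instant with $\theta(s_1)=0$. Just after $s_1$ we have $y>y(s_1)>0$. Since $y(\ell)=0$, there is $s_2>s_1$ with $y(s_2)=y(s_1)$. As $\cos\theta(s_1)=1$, this gives $J(s_2)\le J(s_1)$, a contradiction.

By the mirror symmetry, $\theta\le\frac\pi2$. Both inequalities are strict on $(0,\ell)$ by Lemma~\ref{lem:simple}.
\end{proof}

\subsection{The separatrix and convexity}

Differentiating \eqref{eq:H}, we obtain
\begin{equation}\label{eq:dkappa}
\kappa'=(a-b)\sin\theta\cos\theta-(A\cos\theta-B\sin\theta)\kappa .
\end{equation}
In view of \eqref{eq:Phi}, the function $K=\Phi\kappa$ satisfies
\begin{equation}\label{eq:dK}
K'=\bigl(a(x)-b(y)\bigr)\,\Phi\sin\theta\cos\theta .
\end{equation}
Thus $K$ is monotone on each side of the separatrix $\{a(x)=b(y)\}$.

\begin{proposition}[Convexity]\label{prop:convex}
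We have $\kappa>0$ on $[0,\ell]$, and the second fundamental form of $\Sigma$ is positive definite.
\end{proposition}

\begin{proof}
Along $\gamma$, $x$ increases from $0$ and $y$ decreases to $0$. By Lemma~\ref{lem:coef}(i), $a(x)-b(y)$ decreases strictly from $+\infty$ to $-\infty$, so $\gamma$ crosses the separatrix exactly once. By \eqref{eq:dK}, $K$ increases strictly before the crossing and decreases strictly after it. Since $K(0)=K(\ell)=0$, we conclude that $\kappa>0$ on $(0,\ell)$.

By analyticity, $\theta=\lambda s^j+O(s^{j+1})$ near $s=0$, with $\lambda>0$ and $j\ge1$. Then
\[
\theta'+A\sin\theta=(j+p)\lambda s^{j-1}+O(s^j),\qquad
H-B\cos\theta=H-B(y_0)+O(s^{j+1}).
\]
These two expressions are equal, so $j=1$ and $\kappa(0)>0$. The mirror argument gives $\kappa(\ell)>0$. The other principal curvatures are positive on $(0,\ell)$ by Proposition~\ref{prop:graph}. At an endpoint, each of them tends either to the value of $\kappa$ there or to a principal curvature of a geodesic sphere.
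\end{proof}

Convexity has the following immediate consequences.

\begin{corollary}[First bounds]\label{cor:elementary}\leavevmode
\begin{enumerate}
\item[(i)] Some point $(\bar x,\bar y)$ of $\gamma$ satisfies $\sqrt{A(\bar x)^2+B(\bar y)^2}<H$. In particular, $H>h$.
\item[(ii)] We have $\kappa\le H$, $\sin\theta\le Hx$ and $\cos\theta\le Hy$.
\item[(iii)] We have $x\sin\theta+y\cos\theta\ge1/H$, and $\Sigma$ is a radial graph over $\s^n$ in normal coordinates at $o$.
\end{enumerate}
\end{corollary}

\begin{proof}
At an interior maximum of $\Phi$ we have $A\cos\theta=B\sin\theta$, so \eqref{eq:H} reads $H=\kappa+\sqrt{A^2+B^2}$. This proves (i). The bound $\kappa\le H$ also follows from \eqref{eq:H}. It gives $(\sin\theta)'\le Hx'$, which we integrate from $0$. The third inequality in (ii) is the mirror image of the second. Finally, (ii) implies the inequality in (iii). Hence $\Sigma$ is transverse to the rays from $o$, and its radial projection onto $\s^n$ is a covering, thus a diffeomorphism.
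\end{proof}

\subsection{A bound for the length}

Far from both axes the curvature $\kappa$ has a positive lower bound. Near an axis we use the sign of $I$ or of $J$ instead. By Lemma~\ref{lem:coef}, for every $H>h$ there are $R,\delta,\varepsilon>0$ such that
\begin{equation}\label{eq:constants}
\sqrt{A(R)^2+B(R)^2}\le H-\delta,\qquad
\max\Bigl\{\frac{AF}{f},\frac{BG}{g}\Bigr\}\le1-\varepsilon\quad\text{on }(0,R].
\end{equation}

\begin{proposition}[Length of the profile curve]\label{prop:length}
If \eqref{eq:constants} holds, then
\[
\ell\le 2R+\frac{\pi}{2\delta}+\frac{\pi+2RH}{\varepsilon H}.
\]
\end{proposition}

\begin{proof}
The lines $x=R$ and $y=R$ divide $\QQ$ into four regions. Recall that $x$, $y$ and $\theta$ are monotone. The part of $\gamma$ in $\{x,y\le R\}$ has length at most $2R$. In $\{x,y\ge R\}$ we have $\theta'\ge\delta$, so that part has length at most $\pi/(2\delta)$. In $\{x\le R\le y\}$, the inequality $I\le0$ gives
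\[
A\sin\theta\le H\,\frac{AF}{f}\le(1-\varepsilon)H .
\]
There $B(y)\le B(R)<H$, so \eqref{eq:H} yields $\varepsilon H\le\theta'+Hx'$. Integrating, this part has length at most $(\frac\pi2+RH)/(\varepsilon H)$. In $\{y\le R\le x\}$ the same bound follows from $J\le0$.
\end{proof}

\section{The Jacobi operator}\label{sec:jacobi}

We keep the notation of Section~\ref{sec:profile}. A variation of $\Sigma$ with normal speed $u$ changes the mean curvature at the rate $-Lu$, where $L=\Delta_\Sigma+|\mathrm{II}|^2+\Ric(\nu,\nu)$. For a bi-radial normal variation, the rates of change of $x$, $y$, $\theta$ and $\kappa$ are $u\sin\theta$, $u\cos\theta$, $-u'$ and $-u''-\kappa^2u$. Hence \eqref{eq:H} gives
\begin{equation}\label{eq:L}
Lu=\Delta u+Wu,\qquad \Delta u=\frac{(\Phi u')'}{\Phi},\qquad
W:=\kappa^2+a\sin^2\theta+b\cos^2\theta .
\end{equation}
The function $W$ is analytic and positive on $[0,\ell]$.

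\subsection{The functions \texorpdfstring{$P$}{P} and \texorpdfstring{$Q$}{Q}}

The smooth vector fields $x\nabla x$ and $y\nabla y$ dilate one factor each. We apply $L$ to their normal components.

\begin{definition}[The second pair]
Along $\gamma$ we set
\[
\xi:=x\sin\theta,\qquad \eta:=y\cos\theta,\qquad P:=L\xi,\qquad Q:=L\eta .
\]
\end{definition}

All four are smooth bi-radial functions on $\Sigma$. By Propositions~\ref{prop:graph} and~\ref{prop:convex},
\begin{equation}\label{eq:xieta}
\xi(0)=\eta(\ell)=0,\qquad \xi'>0>\eta'\quad\text{on }(0,\ell).
\end{equation}
The next proposition says that $L$ reverses these two monotonicities. Everything that follows depends on it.

\begin{proposition}[Monotonicity of $P$ and $Q$]\label{prop:PQ}
The function $P$ is strictly decreasing, $Q$ is strictly increasing, and $P+Q>0$ on $(0,\ell)$.
\end{proposition}

\begin{proof}
\emph{Step 1: explicit formulas.} We compute on $(0,\ell)$. Identity \eqref{eq:dK} says that $\Delta\theta=(a-b)\sin\theta\cos\theta$. Therefore
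\[
L(\sin\theta)=\cos\theta\,\Delta\theta-\kappa^2\sin\theta+W\sin\theta=a\sin\theta .
\]
Moreover, by \eqref{eq:Phi} and \eqref{eq:H},
\[
\Delta x=-\kappa\sin\theta+(A\cos\theta-B\sin\theta)\cos\theta=A-H\sin\theta .
\]
The product rule $L\xi=xL(\sin\theta)+2x'(\sin\theta)'+\sin\theta\,\Delta x$ and its mirror image give
\begin{equation}\label{eq:PQ}
\left\{\begin{aligned}
P&=(A+xa)\sin\theta+2\kappa\cos^2\theta-H\sin^2\theta,\\
Q&=(B+yb)\cos\theta+2\kappa\sin^2\theta-H\cos^2\theta .
\end{aligned}\right.
\end{equation}
Adding and using \eqref{eq:H}, we find $P+Q=\kappa+xa\sin\theta+yb\cos\theta>0$.

\emph{Step 2: the derivative.} Since $\alpha'=A-xa$, we can write
\[
P=P_0-\alpha'(x)\sin\theta,\qquad P_0:=2A\sin\theta+2\kappa\cos^2\theta-H\sin^2\theta .
\]
By Lemma~\ref{lem:coef}(ii) and Propositions~\ref{prop:graph} and~\ref{prop:convex}, both $\alpha'(x)$ and $\sin\theta$ are nonnegative and nondecreasing along $\gamma$. It remains to show that $P_0'<0$. Abbreviate $S=\sin\theta$ and $C=\cos\theta$. Then
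\[
\tfrac12P_0'=-aSC+A\kappa C+\kappa'C^2-2\kappa^2SC-H\kappa SC,
\]
while \eqref{eq:dkappa} and \eqref{eq:H} give
\begin{align*}
\kappa'C^2&=(a-b)SC^3-A\kappa C^3+B\kappa SC^2,\\
H\kappa SC&=\kappa^2SC+A\kappa S^2C+B\kappa SC^2 .
\end{align*}
On substitution, the terms containing $A$ and $B$ cancel, and we are left with
\[
P_0'=-2SC\,\bigl(aS^2+bC^2+3\kappa^2\bigr)<0 .
\]
The assertion for $Q$ follows by the mirror symmetry, which reverses $s$.
\end{proof}

\subsection{The separating instant}

For a Lipschitz function $u$ on $[0,\ell]$, let
\[
\DD(u):=\int_0^\ell\bigl(u'^2-Wu^2\bigr)\Phi\,ds .
\]
We now find one point that cuts $\gamma$ into two arcs on which $\DD$ is positive.

\begin{proposition}[Two stable arcs]\label{prop:star}
There is $s_*\in(0,\ell)$ such that $P(s_*)>0$, $Q(s_*)>0$, and $\DD(u)>0$ for every Lipschitz function $u\not\equiv0$ with $u(s_*)=0$.
\end{proposition}

\begin{proof}
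By Green's formula, $\int_0^\ell(\eta P-\xi Q)\Phi\,ds=0$. Hence $\eta P=\xi Q$ at some $s_*\in(0,\ell)$. At this instant $\xi$, $\eta$ and $P+Q$ are positive, and therefore so are $P$ and $Q$. Put
\[
w:=\eta(s_*)\,\xi-\xi(s_*)\,\eta,\qquad\text{so that}\qquad Lw=\eta(s_*)\,P-\xi(s_*)\,Q .
\]
Both functions vanish at $s_*$. By \eqref{eq:xieta}, $w'>0$ on $(0,\ell)$, and by Proposition~\ref{prop:PQ}, $Lw$ is strictly decreasing. Consequently $Lw/w<0$ on $[0,\ell]\setminus\{s_*\}$. Almost everywhere we have Picone's identity
\[
\bigl(u'^2-Wu^2\bigr)\Phi=\Bigl(u'-\frac{w'}{w}u\Bigr)^2\Phi-\frac{Lw}{w}\,u^2\Phi+\Bigl(\Phi\,\frac{w'}{w}\,u^2\Bigr)' .
\]
The function $\Phi w'u^2/w$ vanishes at $0$ and at $\ell$. It also tends to $0$ at $s_*$, because $w'(s_*)>0$ and $u=O(|s-s_*|)$. Integrating over $(0,s_*)$ and $(s_*,\ell)$ gives $\DD(u)>0$.
\end{proof}

We will use the proposition in the following form.

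\begin{corollary}[Nodal intervals contain $s_*$]\label{cor:nodal}
Let $0\le s_1<s_2\le\ell$, and let $u\in C^2[s_1,s_2]$, $u\not\equiv0$, satisfy $uLu\ge0$ on $(s_1,s_2)$. Suppose that $u(s_i)=0$ for each $s_i$ that lies in $(0,\ell)$. Then $s_1<s_*<s_2$.
\end{corollary}

\begin{proof}
Extend $u$ by zero to $[0,\ell]$. Since $\Phi(0)=\Phi(\ell)=0$, integration by parts gives $\DD(u)=-\int_{s_1}^{s_2}uLu\,\Phi\,ds\le0$. By Proposition~\ref{prop:star}, the extension does not vanish at $s_*$.
\end{proof}

\begin{theorem}[Nondegeneracy]\label{thm:nondeg}
On every bi-radial bubble, $L$ is an isomorphism from the bi-radial functions of class $C^{2,1/2}$ onto those of class $C^{0,1/2}$.
\end{theorem}

\begin{proof}
Let $u\not\equiv0$ be bi-radial with $Lu=0$. Then $\int_0^\ell Wu\,\Phi\,ds=0$, so $u$ vanishes at some $s_1\in(0,\ell)$. By uniqueness for linear equations, $u$ does not vanish on any interval. Corollary~\ref{cor:nodal}, applied on $[0,s_1]$ and on $[s_1,\ell]$, gives $s_*<s_1<s_*$. Hence $L$ is injective on bi-radial functions.

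It follows that every element of the full kernel of $L$ has average zero over $\GG$, and so is orthogonal to all bi-radial functions. By the Fredholm alternative, $Lu=\psi$ is solvable for every bi-radial $\psi\in C^{0,1/2}$. The average of a solution over $\GG$ is a bi-radial solution.
\end{proof}

\subsection{The sign of the normal speed}

Let $\phi$ be the bi-radial solution of $L\phi=1$. It is the normal speed with which the bubble moves as $H$ decreases. Since $W>0$, the maximum principle does not determine its sign, and we use the monotonicity of $P$ a second time.

\begin{theorem}[Positivity]\label{thm:positive}
We have $\phi>0$ on $[0,\ell]$.
\end{theorem}

\begin{proof}
\emph{Step 1: a singular Jacobi field.} The equation $Lu=0$ has regular singular points at $0$ and $\ell$, with exponents $\{0,1-p\}$ and $\{0,1-q\}$. Let $u$ be the solution on $(0,\ell]$ that is analytic at $\ell$ and has $u(\ell)=1$. As $s\to0$, we have $u=O(s^{1-p}|\log s|)$, and so $\Phi u\to0$. Since $(\Phi u')'=-W\Phi u$, the limit $\beta:=\lim_{s\to0}\Phi u'$ exists and is finite. For every smooth bi-radial function $\psi$, Green's formula gives
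\begin{equation}\label{eq:green}
\int_0^\ell u\,L\psi\,\Phi\,ds=\bigl[\Phi(u\psi'-u'\psi)\bigr]_0^\ell=\beta\,\psi(0).
\end{equation}
Moreover, $1/\Phi$ is not integrable at $0$, because $p\ge1$. Hence
\begin{equation}\label{eq:blow}
\beta\ne0\quad\Longrightarrow\quad \beta\,u(s)\to-\infty\quad\text{as }s\to0 .
\end{equation}

\emph{Step 2: the sign of $u$.} If $u$ were positive, \eqref{eq:green} with $\psi=1$ would give $\beta>0$, contradicting \eqref{eq:blow}. So $u$ has a largest zero $s_1\in(0,\ell)$. Corollary~\ref{cor:nodal} on $[s_1,\ell]$ shows that $s_1<s_*$. The same corollary excludes a zero $s_0\in(0,s_1)$, since $s_*\notin(s_0,s_1)$. The zero $s_1$ is simple, so $u<0$ on $(0,s_1)$ and $u>0$ on $(s_1,\ell]$. By \eqref{eq:blow}, $\beta\ge0$.

\emph{Step 3: the endpoints.} Take $\psi=P(s_1)\phi-\xi$ in \eqref{eq:green}. Since $\xi(0)=0$,
\[
\beta\,P(s_1)\,\phi(0)=\int_0^\ell u\,\bigl(P(s_1)-P\bigr)\Phi\,ds .
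\]
Both $u$ and $P(s_1)-P$ have the sign of $s-s_1$, so the integral is positive. As $\beta\ge0$ and $P(s_1)>P(s_*)>0$, we conclude that $\phi(0)>0$. The mirror argument, with $Q$, gives $\phi(\ell)>0$.

\emph{Step 4: the interior.} Suppose that $\phi$ vanishes somewhere, and let $t_1\le t_2$ be its first and last zeros. On $[0,t_1]$ and on $[t_2,\ell]$ we have $\phi L\phi=\phi\ge0$. Corollary~\ref{cor:nodal} gives $s_*<t_1\le t_2<s_*$, a contradiction.
\end{proof}

\section{Embedded bubbles}\label{sec:bubbles}

This section proves Theorems~\ref{thmA} and~\ref{thmB}. Since the preceding results hold for every bi-radial bubble in every product under consideration, we can count the bubbles while the curvature of $M$ is scaled to zero.

\subsection{Existence and uniqueness}

Identify $M$ with $\R^{p+1}\times\R^{q+1}$ by normal coordinates at $o$. Then $\GG$ acts linearly, and $x$ and $y$ are the Euclidean norms of the two components. Let $\mathbf g_{ij}(z)$ be the metric of $M$. For $t\in[0,1]$, let $M^t$ be $\R^{n+1}$ with the metric $\mathbf g_{ij}(tz)$, which is smooth in $(t,z)$. This is the product obtained by multiplying the constant $c$ of each factor by $t$, so $M^1=M$ and $M^0$ is Euclidean. Its coefficients satisfy
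\begin{equation}\label{eq:scaling}
A_t(x)=\frac{\alpha(tx)}{x}\le A(x),\qquad \frac{A_tF_t}{f_t}(x)=\frac{AF}{f}(tx),
\end{equation}
where the last expression means $p/(p+1)$ at $t=0$, and likewise in the second factor.

\begin{theorem}[One bubble for each mean curvature]\label{thm:unique}
The space $M$ contains exactly one bi-radial bubble $\Sigma_H$ of mean curvature $H$ if $H>h$, and none if $H\le h$.
\end{theorem}

\begin{proof}
The second assertion is Corollary~\ref{cor:elementary}(i). Fix $H>h$. Let $X^k$ be the space of $\GG$-invariant functions of class $C^{k,1/2}$ on $\s^n$. For positive $\rho\in X^2$, let $\mathcal H(t,\rho)\in X^0$ be the mean curvature in $M^t$ of the radial graph $\{\rho(\omega)\omega:\omega\in\s^n\}$. The map $\mathcal H$ is smooth. By Corollary~\ref{cor:elementary}(iii), the bi-radial bubbles of mean curvature $H$ in $M^t$ correspond bijectively to the fiber over $t$ of
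\[
\mathcal Z:=\{(t,\rho)\in[0,1]\times X^2:\ \rho>0,\ \mathcal H(t,\rho)=H\}.
\]

\emph{Step 1: local structure.} At a point of $\mathcal Z$ the mean curvature is constant, so only the normal component of a variation affects it. With $r=\sqrt{x^2+y^2}$,
\begin{equation}\label{eq:lin}
D_\rho\mathcal H\,[\dot\rho]=-L\bigl(\langle\nabla r,\nu\rangle\,\dot\rho\bigr),\qquad \langle\nabla r,\nu\rangle=\frac{\xi+\eta}{r}>0 .
\end{equation}
By Theorem~\ref{thm:nondeg}, applied in $M^t$, this is an isomorphism from $X^2$ onto $X^0$. The implicit function theorem shows that the projection $\mathcal Z\to[0,1]$ is a local homeomorphism.

\emph{Step 2: compactness.} Choose $R,\delta,\varepsilon$ satisfying \eqref{eq:constants} in $M$. By \eqref{eq:scaling}, they satisfy it in every $M^t$. Since $x,y\le\ell$, Proposition~\ref{prop:length} bounds $\rho$ from above, uniformly on $\mathcal Z$. By Corollary~\ref{cor:elementary}(iii),
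\[
\frac{\rho^2}{\sqrt{\rho^2+|\nabla\rho|^2}}=\xi+\eta\ge\frac1H ,
\]
so $\rho\ge1/H$ and $|\nabla\rho|\le H\rho^2$. The principal curvatures of the graph in the Euclidean metric are $\kappa$, $\sin\theta/x$ and $\cos\theta/y$, and they lie in $(0,H]$ by Corollary~\ref{cor:elementary}(ii). Hence $\rho$ is uniformly bounded in $C^2$. The quasilinear equation $\mathcal H(t,\rho)=H$ is then uniformly elliptic with uniformly Lipschitz coefficients, and the Schauder estimates bound $\rho$ in $C^{2,3/4}$. Thus $\mathcal Z$ is compact.

\emph{Step 3: counting.} By Steps 1 and 2, the number of points of $\mathcal Z$ over $t$ is finite and independent of $t$. In $M^0$ every bubble is a round sphere \cite{Alexandrov}. The only bi-radial one with mean curvature $H$ is the sphere of radius $n/H$ about the origin. So the number is one.
\end{proof}

\subsection{The foliation}

We now let $H$ vary.

\begin{theorem}[The bubbles foliate]\label{thm:foliation}
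Let $\rho_H$ be the radial function of $\Sigma_H$. The map $(H,\omega)\mapsto\rho_H(\omega)\omega$ is a diffeomorphism from $(h,\infty)\times\s^n$ onto $M\setminus\{o\}$. The volume $V(H)=|\Omega_H|$ satisfies $V'<0$ and takes every positive value.
\end{theorem}

\begin{proof}
By uniqueness and the implicit function theorem, $\rho_H$ depends smoothly on $H$. Differentiating $\mathcal H(1,\rho_H)=H$ and using \eqref{eq:lin}, we get
\[
\langle\nabla r,\nu\rangle\,\partial_H\rho_H=-\phi .
\]
By Theorem~\ref{thm:positive}, $\partial_H\rho_H<0$, and so $V'<0$. It remains to find the limits of $\rho_H$.

For large $H$, condition \eqref{eq:constants} holds with $R=H^{-1/2}$, $\delta=H/2$ and $\varepsilon$ independent of $H$, because $A(R)$ and $B(R)$ are $O(H^{1/2})$. Proposition~\ref{prop:length} then shows that $\rho_H\to0$ uniformly as $H\to\infty$.

As $H\downarrow h$, the point of Corollary~\ref{cor:elementary}(i) satisfies $A(\bar x)\to h_1$ and $B(\bar y)\to h_2$. Hence $\bar x\to\infty$ and $\bar y\to\infty$. By Proposition~\ref{prop:graph}, $\Omega_H$ contains $\{x<\bar x,\ y<\bar y\}$, so $\rho_H\to\infty$ uniformly.
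\end{proof}

\subsection{Symmetry}

To pass from Theorem~\ref{thm:unique} to Theorem~\ref{thmA} we need the following result of Hsiang and Hsiang \cite{HH}, whose short proof we recall.

\begin{proposition}[Reflection]\label{prop:reflection}
If both factors have constant curvature, then every bubble $\Sigma\subset M$ is bi-radial about some point.
\end{proposition}

\begin{proof}
Let $o_i$ be the center of the smallest closed ball of $M_i$ containing the projection of $\Sigma$. Take a unit speed geodesic $\sigma$ of $M_1$ with $\sigma(0)=o_1$, and let $N_t$ be the totally geodesic hyperplane orthogonal to $\sigma$ at $\sigma(t)$. The hypersurfaces $N_t\times M_2$ foliate $M$, and the reflection in each of them is an isometry. Alexandrov's method of moving planes \cite{Alexandrov} yields a value of $t$ whose reflection preserves $\Sigma$. This reflection fixes $o_1$, so $t=0$. As $\sigma$ varies, these reflections generate $O(p+1)$. The same argument applies to the second factor.
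\end{proof}

Since $M$ is homogeneous, Theorem~\ref{thmA} follows.

\section{Isoperimetric regions}\label{sec:iso}

In this section both factors have the ball property, and we prove Theorem~\ref{thmC} and Corollary~\ref{thmD}. We use three standard facts.

\begin{itemize}
\item[(F1)] In a homogeneous manifold of infinite volume there is an isoperimetric region of each volume, and every isoperimetric region is bounded (see \cite{Ritore}).
\item[(F2)] An isoperimetric region of $M^{n+1}$ has an open representative whose boundary is the closure of its reduced boundary. Outside a closed singular set of Hausdorff dimension at most $n-7$, this boundary is an analytic hypersurface of constant mean curvature. A boundary point is regular if the region lies on one side of a smooth hypersurface through it (see \cite{Morgan,Maggi,Ritore}).
\item[(F3)] For a bounded set $E$ of finite perimeter, let $S_2E$ be obtained by replacing each slice $E_z:=\{\zeta\in M_2:(z,\zeta)\in E\}$ by the ball about $o_2$ of the same volume. Then $|S_2E|=|E|$ and $\Per(S_2E)\le\Per(E)$. The same holds for the symmetrization $S_1$ in the first factor.
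\end{itemize}

Fact (F3) is Schwarz symmetrization in a product \cite[Section~3.2]{Ros}, \cite{MHH}. It applies because the balls of each factor are isoperimetric and their metric neighborhoods are concentric balls. The version for Minkowski content implies the version for perimeter by smooth approximation, since symmetrization does not increase $L^1$ distances.

\subsection{Symmetrization}

We first identify the regions obtained by symmetrizing in both factors.

\begin{proposition}[The symmetrized region]\label{prop:symm}
If $E$ is an isoperimetric region, then $S_2S_1E=\Omega_H$, where $V(H)=|E|$. Consequently, every $\Omega_H$ is isoperimetric.
\end{proposition}

\begin{proof}
By (F1) and (F3), $E^*:=S_2S_1E$ is a bounded isoperimetric region. The slice of $S_1E$ over $z\in M_1$ depends only on $x(z)$, and it shrinks as $x(z)$ grows. Hence $E^*=\{y<Y(x)\}$ with $Y$ nonincreasing. Let $x_0:=\sup\{x:Y(x)>0\}$ and $y_0:=Y(0+)$, both of which are positive. The image of $\partial E^*$ in $\overline\QQ$ is the graph of $Y$, completed by vertical segments at the jumps. It is a connected curve that meets the axes only at $(0,y_0)$ and $(x_0,0)$.

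The singular set is $\GG$-invariant, and the orbits over $\QQ$ have dimension $n-1$, so by (F2) they are regular. The two remaining orbits are regular because $E^*$ lies in $\{x\le x_0\}$ and in $\{y\le y_0\}$. Thus $\partial E^*$ is a bi-radial bubble, and $E^*=\Omega_H$ for some $H$ by Theorem~\ref{thm:unique}. The last assertion follows from (F1) and the injectivity of $V$.
\end{proof}

\subsection{The equality case}

It remains to undo the two symmetrizations, one at a time.

\begin{proposition}[Rigidity]\label{prop:rigid}
Let $E$ be an isoperimetric region with $S_2E=\Omega_H$. Then $E=(\mathrm{id}\times\varphi)(\Omega_H)$ for some isometry $\varphi$ of $M_2$.
\end{proposition}

\begin{proof}
Write the profile curve of $\Sigma_H$ as $y=Y(x)$, $0\le x\le x_0$, and regard $\theta$ as a function of $x$, extended by $\frac\pi2$ for $x\ge x_0$. We view $Y$ and $\theta$ as radial functions on $M_1$. The field $X:=\sin\theta\,\nabla x$ is locally Lipschitz on $M_1$, because $\theta(0)=0$ and $d(\sin\theta)/dx=\kappa$ is bounded on $(0,x_0)$.

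\emph{Step 1: the slices are balls.} Let $D$ be a bounded set of finite perimeter, with outer normal $(\nu_1,\nu_2)\in TM_1\times TM_2$. The projection of the reduced boundary $\partial^*D$ to $M_1$ has coarea factor $|\nu_2|$. By the divergence theorem and the coarea formula,
\begin{equation}\label{eq:calib}
\int_{M_1}\bigl(|D_z|\dive X+\cos\theta\,\Per(D_z)\bigr)dz
=\int_{\partial^*D}\bigl(\langle X,\nu_1\rangle+\cos\theta\,|\nu_2|\bigr)\le\Per(D).
\end{equation}
The inequality uses $|X|^2+\cos^2\theta=1$, and it is an equality for $D=\Omega_H$. For almost every $z$, the slices of $E$ and $\Omega_H$ have the same volume, so $\Per(E_z)\ge\Per((\Omega_H)_z)$. On the other hand, $\Per(E)=\Per(\Omega_H)$. Comparing \eqref{eq:calib} for the two sets and using the ball property, we obtain:
\begin{itemize}
\item[(a)] for almost every $z$ with $x(z)<x_0$, the slice $E_z$ is a ball of radius $Y(z)$;
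\item[(b)] $\nu_1=X$ and $|\nu_2|=\cos\theta$ almost everywhere on $\partial^*E$, and hence, by continuity, at every regular point.
\end{itemize}

\emph{Step 2: their centers are locally constant.} By (a) and the coarea formula, $\partial E$ has a regular point with $\nu_2\ne0$, and by (b) this point has $x<x_0$. Near it the projection $\partial E\to M_1$ is a submersion. Choose a smooth section $z\mapsto(z,\zeta(z))$ over a connected open set $U\subset\{x<x_0\}$, and define the smooth map
\[
\mu:U\to M_2,\qquad \mu(z):=\exp_{\zeta(z)}\Bigl(-Y(z)\frac{\nu_2}{|\nu_2|}\Bigr).
\]
For almost every $z\in U$, the ball $E_z$ has $\zeta(z)$ as a boundary point, with outer normal $\nu_2/|\nu_2|$, so its center is $\mu(z)$. Therefore
\[
E\cap(U\times M_2)=\{(z,\zeta):\ z\in U,\ \dist(\zeta,\mu(z))<Y(z)\}.
\]
Let $e$ be a unit vector at $\mu(z)$. Differentiating the defining function at the boundary point $(z,\exp_{\mu(z)}(Y(z)e))$, we find
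\[
\frac{\nu_1}{|\nu_2|}=-\nabla Y-(d\mu)^*e .
\]
By (b), the left-hand side does not depend on $e$. Replacing $e$ by $-e$ gives $d\mu=0$, so $\mu$ is constant. Let $\varphi$ be an isometry of $M_2$ taking $o_2$ to this constant. Then $\partial E$ contains a nonempty open subset of $\Sigma':=(\mathrm{id}\times\varphi)(\Sigma_H)$.

\emph{Step 3: analytic continuation.} Let $T$ be the singular set of $\partial E$. By (F2), $\Sigma'\setminus T$ is connected and dense in $\Sigma'$. Consider the points of $\Sigma'\setminus T$ having a neighborhood in $\Sigma'$ that is contained in $\partial E$. They form a nonempty open set. This set is also closed in $\Sigma'\setminus T$. Indeed, a limit point is a regular point of $\partial E$, so near it $\partial E$ is the zero set of an analytic function, and the restriction of this function to $\Sigma'$ vanishes on an open set. Hence $\Sigma'\subset\partial E$. Since $\Per(E)=|\Sigma'|$, the relatively open set $\partial E\setminus\Sigma'$ carries no perimeter, and so it is empty. As $E$ is bounded, it is the region enclosed by $\Sigma'$.
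\end{proof}

We can now complete the proofs of the last two statements of the introduction.

\begin{proof}[Proof of Theorem~\ref{thmC}]
Each $\Omega_H$ is isoperimetric by Proposition~\ref{prop:symm}. Conversely, let $E$ be isoperimetric, with $|E|=V(H)$. Then $S_1E$ is isoperimetric and $S_2S_1E=\Omega_H$, so Proposition~\ref{prop:rigid} gives $S_1E=(\mathrm{id}\times\varphi)(\Omega_H)$. Isometries of the second factor commute with $S_1$. After moving $E$, we may therefore assume that $S_1E=\Omega_H$. The mirror image of Proposition~\ref{prop:rigid} now shows that $E$ is congruent to $\Omega_H$. By Theorem~\ref{thm:foliation}, the volume determines $H$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{thmD}]
By Theorem~\ref{thmC}, $\mathcal I_M(V(H))=|\Sigma_H|$. Since $V$ is a diffeomorphism, $\mathcal I_M$ is smooth. Formula \eqref{eq:first} gives $\mathcal I_M'(V(H))=H$, and hence $\mathcal I_M''(V(H))=1/V'(H)<0$.
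\end{proof}

\end{document}
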